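\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\sm}{\setminus}
\newcommand{\Forb}{\mathrm{Forb}^*}
\newcommand{\claim}[2]{\par\smallskip\noindent(#1)\ \emph{#2}\par\smallskip}

\title{Structure and stable sets of graphs with no induced\\ subdivision of a subcubic graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every graph $H$ of maximum degree at most three, we give a decomposition theorem for the graphs with no induced subdivision of $H$. We deduce that the maximum weight stable set problem has a quasi-polynomial time approximation scheme and a subexponential exact algorithm on these graphs. Under the Exponential Time Hypothesis, neither exists for any other $H$. This proves and extends a conjecture of Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e. It also gives a quasi-polynomial time approximation scheme for every class that excludes an induced minor.
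\end{abstract}

\section*{Introduction}

Let $\Forb(H)$ be the class of graphs in which no induced subgraph is a subdivision of $H$. In his habilitation thesis, Trotignon~\cite{Tro} asks how far classes closed under induced subgraphs can be described by a general theory, as minor-closed classes are. The classes $\Forb(H)$ are among his main test cases, and he decomposes a few of them, one at a time. He observes that line graphs keep returning as a basic class, and that three-in-a-tree is a tool of wide scope. He also observes that the cutsets needed for rich classes are hard to use in optimization.

We give one decomposition theorem for all \emph{subcubic} graphs $H$, that is, all graphs of maximum degree at most~3. Its basic structure is the line graph, its proof relies on three-in-a-tree, and it can be used to compute stable sets.

The statement uses the strip decompositions of Chudnovsky and Seymour~\cite{CS}, defined in Section~\ref{s:tree}. Informally, they describe a graph as a line graph whose vertices have been replaced by arbitrary graphs, called blocks. A \emph{measure} on a graph is an assignment of non-negative numbers to its vertices, with sum~1.

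\begin{theorem}\label{t:dec}
For every subcubic graph $H$ there is a constant $c$ with the following property. Let $0<\delta\le 1/2$, let $G\in\Forb(H)$ and let $\mu$ be a measure on $G$. Then either:
\begin{itemize}
\item some vertex $v$ satisfies $\mu(N[v])>\delta^c$; or
\item there is a set $S$ with $\mu(S)\le\delta$ such that $G\sm S$ has a strip decomposition whose blocks all have measure at most $1/2$.
\end{itemize}
For rational $\mu$ and $\delta$, one of these outcomes can be found in polynomial time.
\end{theorem}

Both outcomes are useful in optimization: one can branch on the vertex $v$, and a strip decomposition leads to a matching problem.

\begin{theorem}\label{t:alg}
For every subcubic graph $H$ there are $a,b>0$ such that, for vertex-weighted graphs of $\Forb(H)$ on $n$ vertices:
\begin{itemize}
\item a stable set of weight at least $1-\varepsilon$ times the maximum can be computed in time $2^{O((\log n/\varepsilon)^{b})}$;
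\item a stable set of maximum weight can be computed in time $2^{O(n^{1-a})}$.
\end{itemize}
\end{theorem}

An algorithm of the first kind is a \emph{quasi-polynomial time approximation scheme} (QPTAS). An exact polynomial algorithm cannot be expected, because $\Forb(K_{3,3})$ contains all planar graphs. Theorem~\ref{t:alg} classifies all classes defined by forbidding induced subdivisions.

\begin{corollary}\label{c:dich}
Let $\mathcal H$ be any set of graphs, and consider the maximum weight stable set problem on $\bigcap_{H\in\mathcal H}\Forb(H)$. Under the Exponential Time Hypothesis, these three conditions are equivalent:
\begin{enumerate}
\item some member of $\mathcal H$ is subcubic;
\item the problem has a QPTAS;
\item the problem can be solved in time $2^{o(n)}$.
\end{enumerate}
\end{corollary}

An \emph{induced minor} is obtained by deleting vertices and contracting edges.

\begin{corollary}\label{c:minor}
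For every graph $K$, the maximum weight stable set problem has a QPTAS on the graphs with no induced minor isomorphic to $K$.
\end{corollary}

Let us compare this with what was known. By a theorem of Alekseev~\cite{Ale}, the stable set problem is NP-hard on $H$-free graphs unless every component of $H$ is a path or a subdivided claw. For those remaining graphs $H$, Chudnovsky, Pilipczuk, Pilipczuk and Thomass\'e~\cite{CPPT} gave a QPTAS and a subexponential algorithm. These were improved by Majewski et al.~\cite{Maj}, and Gartland et al.~\cite{Gar} then found an exact quasi-polynomial algorithm. The work closest to ours is~\cite{CPPT}. Its authors conjecture that a QPTAS and a subexponential algorithm exist on $\Forb(H)$ for every subcubic \emph{forest} $H$, and they prove this for forests with very few vertices of degree~3.

For classes that exclude an induced minor, Korhonen and Lokshtanov~\cite{KL} proved a separator theorem and gave a subexponential algorithm. Separators alone do not suffice for $\Forb(H)$, as line graphs of expanders show. A QPTAS was known for several geometric classes, such as intersection graphs of polygons~\cite{AHW}. Corollary~\ref{c:minor} covers all intersection graphs of curves in the plane, and needs no drawing. For recent general results on the chromatic number of these classes, see~\cite{Abr,HIMW}.

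\subsection*{Outline of the paper}

Section~\ref{s:tree} derives from three-in-a-tree a sufficient condition for three vertices to lie in an induced tree. The condition involves a loose form of subdivided claw, which we call a spider.

In Section~\ref{s:spider}, we show that an expander with no decomposition contains spiders everywhere. The tree given by three-in-a-tree may dominate much of the graph, so we keep only a small part of it, around its center. In Section~\ref{s:link}, we link many spiders by short paths. In Section~\ref{s:main}, a second use of three-in-a-tree turns the linked spiders into a subdivision of $H$, which proves Theorem~\ref{t:dec}.

Section~\ref{s:stable} contains the algorithms.

\subsection*{How to read this paper}

Graphs are finite and simple. For a set $X$ of vertices, $N[X]$ is its closed neighborhood and $N(X)=N[X]\sm X$. Two sets \emph{touch} if they intersect or are joined by an edge. Otherwise they are \emph{anticomplete}. A set is \emph{connected} if it is non-empty and induces a connected graph. Paths need not be induced unless we say so.

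A measure $\mu$ is \emph{$\eta$-light} if $\mu(N[v])\le\eta$ for all vertices $v$. The word \emph{weight} is kept for the input of the stable set problem. Weights are non-negative integers, and running times omit factors polynomial in their size.

\section{A tool for decomposition: three-in-a-tree}\label{s:tree}

A \emph{strip decomposition} of a graph $G$ consists of:
\begin{itemize}
\item a graph $R$, whose vertices are called \emph{nodes};
\item a partition of $V(G)$ into possibly empty parts $X_u$, $X_e$, $X_t$, indexed by the nodes $u$, the edges $e$ and the triangles $t$ of $R$;
\item a non-empty set $X_{e,u}\subseteq X_e$ for each end $u$ of each edge $e$ of $R$.
\end{itemize}
They must satisfy two conditions.
\begin{enumerate}
\item[(a)] If distinct edges $e,f$ share an end $u$, then $X_{e,u}$ is complete to $X_{f,u}$.
\item[(b)] Every other edge of $G$ between two parts joins $X_u$ to some $X_{e,u}$, or joins $X_t$ to $X_{e,u}\cap X_{e,v}$ for some edge $e=uv$ of $t$.
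\end{enumerate}
In~\cite{Maj} this is called a rigid extended strip decomposition. If each $X_e$ is a single vertex and the other parts are empty, then $G$ is the line graph of $R$. If $R$ has no edges, we just have a partition into pairwise anticomplete sets.

The \emph{blocks} are the sets $X_u$ where $u$ is an isolated node, and the sets
\[
A_e=X_e\cup X_u\cup X_v\cup\bigcup_{t\ni e}X_t
\]
where $e=uv$ is an edge of $R$. Every part is contained in a block. Put $K_u=\bigcup_{e\ni u}X_{e,u}$. From the definitions,
\begin{equation}\tag{$*$}
N(A_e)\subseteq (K_u\cup K_v)\sm X_e .
\end{equation}
By~(a), this set is dominated by one vertex of $X_{e,u}$ together with one vertex of $X_{e,v}$. So the neighborhood of every block is dominated by at most two vertices.

A vertex $z$ is \emph{peripheral} if $K_u=\{z\}$ for some node $u$ of degree~1.

\begin{theorem}[Chudnovsky and Seymour~\cite{CS}; see also~\cite{Maj}]\label{t:cs}
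Given a connected graph and three of its vertices, one can find in polynomial time either an induced tree containing them, or a strip decomposition in which all three are peripheral.
\end{theorem}

The next lemma extends a lemma of~\cite{CPPT} about three paths with peripheral ends.

\begin{lemma}\label{l:three}
Consider a strip decomposition of $G$ and pairwise anticomplete connected sets $B_1,B_2,B_3$. Suppose that each $B_i$ contains a peripheral vertex or is contained in no block. Then no block touches all three sets.
\end{lemma}

\begin{proof}
Suppose that $B_i$ contains a peripheral vertex $z$, with $K_u=\{z\}$. Add to $G$ and to $B_i$ a new vertex $z'$ adjacent only to $z$. Add to $R$ a pendant edge at $u$, with part $\{z'\}$. This gives a strip decomposition in which the old blocks are still blocks, and no block contains both $z$ and $z'$. So we may assume that no $B_i$ is contained in a block.

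\claim{1}{For every node $u$, at most one $B_i$ meets $K_u$.}

Suppose that $B_1$ and $B_2$ do. By~(a), there is an edge $e=uv$ such that both meet $X_{e,u}$ and neither meets $K_u\sm X_e$. The set $B_2$ meets $A_e$ and is not contained in it. So by~$(*)$ it meets $K_v\sm X_e$. By~(a), $B_1$ is then disjoint from $X_{e,v}$.

Put $A'=X_u\cup(X_e\sm X_{e,v})$. By~(a) and~(b), $N(A')\subseteq X_{e,v}\cup(K_u\sm X_e)$. Hence $B_1$ meets $A'$ and avoids $N(A')$. So $B_1\subseteq A'\subseteq A_e$, a contradiction. Thus~(1) holds.

If a block $A$ touches $B_i$, then $B_i$ meets $N(A)$, because $B_i$ is connected and not contained in $A$. By~$(*)$ and~(1), this happens for at most two values of $i$.
\end{proof}

A \emph{spider} consists of a vertex, its \emph{head}, and three pairwise anticomplete connected sets, its \emph{legs}. Each leg avoids the head and contains a neighbor of it. We identify a spider with the union of its head and legs.

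In the following lemma, the sets $Q_i$ may touch the rest of the spider in any way.

\begin{lemma}\label{l:repair}
Let $G$ be a connected graph with a spider $T$ and three vertices $z_1,z_2,z_3$. Suppose that for each leg $B$ of $T$ there are pairwise anticomplete connected sets $Q_1,Q_2,Q_3$ that all touch $B$, with $z_i\in Q_i$. Then some induced tree of $G$ contains $z_1,z_2,z_3$.
\end{lemma}

\begin{proof}
Otherwise, take the strip decomposition given by Theorem~\ref{t:cs}. A block containing the head touches all three legs. So by Lemma~\ref{l:three}, some leg $B$ is contained in a block. This block touches the three sets $Q_i$ associated with $B$, which contradicts Lemma~\ref{l:three}.
\end{proof}

\section{Spiders in expanders}\label{s:spider}

Let $0<\phi\le1$. A graph $G$ with a measure $\mu$ is a \emph{$\phi$-expander} if
\begin{equation}\tag{E}
\mu(N(X))\ge\phi\,\mu(X)\qquad\text{whenever }\mu(X)\le1/2 .
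\end{equation}
A set $S$ \emph{breaks} $G$ if $G\sm S$ has a strip decomposition whose blocks all have measure at most $1/2$. This holds in particular when all components of $G\sm S$ have measure at most $1/2$.

We first record the usual ball-growing argument.

\begin{lemma}\label{l:short}
Let $G$ be a $\phi$-expander and $\gamma>0$. Let $A,B$ be sets of measure at least $\gamma$, and let $\mu(F)\le\phi\gamma/4$. In $G\sm F$, the vertices at distance at most $\lceil 1/(\phi\gamma)\rceil$ from $A\sm F$ have measure more than $1/2$. Moreover, $G\sm F$ has a path from $A$ to $B$ on at most $5/(\phi\gamma)$ vertices.
\end{lemma}

\begin{proof}
Let $A_r$ be the set of vertices at distance at most $r$ from $A\sm F$ in $G\sm F$. Then $\mu(A_0)\ge3\gamma/4$. As long as $\mu(A_r)\le1/2$, condition~(E) gives
\[
\mu(A_{r+1})\ge\mu(A_r)+3\phi\gamma/4-\mu(F)\ge\mu(A_r)+\phi\gamma/2 .
\]
The first statement follows. It also holds for $B$, so the two balls meet. This gives a path on at most $2\lceil 1/(\phi\gamma)\rceil+1\le5/(\phi\gamma)$ vertices.
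\end{proof}

To find a spider, we apply three-in-a-tree to vertices of a Gy\'arf\'as path~\cite{Gya}. This combination comes from~\cite{CPPT,Maj}.

\begin{lemma}\label{l:spider}
Let $G$ be a $\phi$-expander with an $\eta$-light measure. Put $\sigma=\phi^2/200$, and suppose that $\eta\le\gamma\le\sigma$ and $\mu(F)\le\sigma$. Then either:
\begin{itemize}
\item some set of measure at most $\phi$ breaks $G$; or
\item $G\sm F$ has a spider $T$ such that $\mu(N[T])\le7\gamma$, and $\mu(N[B])\ge\gamma$ for each leg $B$.
\end{itemize}
Neighborhoods are taken in $G$.
\end{lemma}

\begin{proof}
Suppose that the first outcome fails. Call a set \emph{big} if its measure exceeds $1/2$.

\claim{1}{$G\sm F$ has an induced path $P$ with $\mu(N[P])>\phi-\sigma$.}

Let $C_0$ be the big component of $G\sm F$, and let $p_1\in C_0$. Suppose that $p_1,\dots,p_i$ are chosen and that $G\sm(F\cup N[\{p_1,\dots,p_i\}])$ has a big component $C_i$. Then $C_i$ is a proper subset of the connected set $C_{i-1}$, since $p_i$ touches $C_{i-1}$. Choose $p_{i+1}\in C_{i-1}\sm C_i$ with a neighbor in $C_i$. It is adjacent to $p_i$ and to none of $p_1,\dots,p_{i-1}$. When this stops, we have an induced path $P$ such that $F\cup N[P]$ breaks $G$. Thus~(1) holds.

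\smallskip
Starting from one end of $P$, cut out subpaths $D_1,Q_1,D_2,Q_2,D_3,Q_3$ in this order. They are consecutive, except that we skip one vertex after $Q_1$ and one after $Q_2$. Each is as short as possible subject to
\[
\mu(N[D_i])\ge\gamma,\qquad \mu(N[Q_i])\ge\phi/10 .
\]
Each threshold is exceeded by at most $\eta$. We do not run out of vertices, because $3\gamma+3\phi/10+8\eta<\phi-\sigma$. Let $z_i$ be the first vertex of $Q_i$, and put
\[
S=\bigl(F\cup N[D_1\cup D_2\cup D_3]\bigr)\sm\{z_1,z_2,z_3\}.
\]
Then $\mu(S)\le7\sigma$. Since $P$ is induced, the $Q_i$ are pairwise anticomplete and disjoint from $S$.

\claim{2}{A big set $A$ with $\mu(N(A)\sm S)\le2\eta$ touches $Q_1$, $Q_2$ and $Q_3$.}

We have $\mu(N(A))\le9\sigma$. The set $X=V(G)\sm N[A]$ is not big and $N(X)\subseteq N(A)$. So $\mu(X)\le9\sigma/\phi$ by~(E). Hence $\mu(V(G)\sm A)\le18\sigma/\phi<\phi/10$, and $A$ meets each $N[Q_i]$. Thus~(2) holds.

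\smallskip
Let $C$ be the big component of $G\sm S$. By~(2), it contains the three paths $Q_i$. Apply Theorem~\ref{t:cs} to $G[C]$ and $z_1,z_2,z_3$.

Suppose that we get a strip decomposition. The neighborhood in $G[C]$ of each block has measure at most $2\eta$. So by~(2) and Lemma~\ref{l:three}, no block is big. Adding the other components of $G\sm S$ as isolated nodes shows that $S$ breaks $G$, a contradiction.

So we get an induced tree. Together with $D_1,D_2,D_3$ it forms an induced tree of $G\sm F$, in which $D_i$ is a pendant path attached at $z_i$. The smallest subtree containing the three paths $D_i$ is a subdivided claw, with one $D_i$ in each leg. In each leg, keep the shortest subpath $B$ starting next to the head such that $\mu(N[B])\ge\gamma$. The resulting spider $T$ satisfies $\mu(N[T])\le3\gamma+4\eta\le7\gamma$.
\end{proof}

\section{Linking the spiders}\label{s:link}

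A \emph{plan} of size $m$ is a list of at most $m$ \emph{demands} on spiders $T_1,\dots,T_m$ that are still to be found. Each demand names two legs, belonging to different spiders. A \emph{realization} of the plan in $G$ consists of pairwise anticomplete spiders $T_1,\dots,T_m$ and, for each demand, a connected set called its \emph{link}, such that:
\begin{itemize}
\item each link touches the two legs named by its demand;
\item each link is anticomplete to the $m-2$ other spiders and to all other links.
\end{itemize}

Short paths in expanders are a classical way to build minors and subdivisions~\cite{PRS,KS}. The difficulty here is that a new spider may cut an older one off from the rest of the graph before they are linked. To prevent this, we reserve many possible beginnings for each future link.

\begin{lemma}\label{l:link}
Let $\phi\le1/(600m)$ and $\eta=\phi^{6m+17}$. Let $G$ be a $\phi$-expander with an $\eta$-light measure. Then either some set of measure at most $\phi$ breaks $G$, or every plan of size $m$ has a realization in $G$.
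\end{lemma}

\begin{proof}
Suppose that the first outcome fails, and fix a plan. Put
\[
\beta=\phi^3,\qquad \gamma_j=\phi^{2(m-j)+5}\quad(0\le j\le m),\qquad L=1/\gamma_0 .
\]
So $\gamma_{j-1}=\phi^2\gamma_j$, $\gamma_m=\phi^2\beta$ and $\eta=\phi^2\gamma_0^3$. Also $5/(\phi\gamma_j)\le L$ for $j\ge1$.

A \emph{broom} for a leg $B$ consists of:
\begin{itemize}
\item a set $D$, its \emph{handle}, with $\mu(N[D])\le2\beta$;
\item a set $Y$ of \emph{tips}, with $\mu(Y)\ge\beta$;
\item for each $y\in Y$, a path $P_y$ from $N[B]$ to $y$, on at most $L$ vertices, all of which except possibly $y$ lie in $D$.
\end{itemize}
A set \emph{spoils a fraction $f$} of the broom if the tips $y$ for which it touches $P_y$ have measure $f\mu(Y)$. A vertex is \emph{harmful} to the broom if it spoils a fraction greater than $\phi^2/L$.

\claim{1}{The vertices harmful to a broom have measure at most $\gamma_0$.}

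Let $f(v)$ be the fraction spoiled by $v$. Counting in two ways gives
\[
\sum_v\mu(v)f(v)=\frac1{\mu(Y)}\sum_{y\in Y}\mu(y)\,\mu(N[P_y])\le L\eta .
\]
So the harmful vertices have measure at most $L^2\eta/\phi^2=\gamma_0$. Thus~(1) holds.

\smallskip
We work in rounds $j=1,\dots,m$. In round $j$ we choose $T_j$ so that $\mu(N[T_j])\le7\gamma_j$, and $\mu(N[B])\ge\gamma_j$ for each of its legs $B$. A demand between $T_i$ and $T_j$, with $i<j$, receives a broom in round $i$. It receives a link on at most $2L$ vertices in round $j$.

At any moment of round $j$, let $F$ be the union of:
\begin{itemize}
\item the sets $N[T_i]$ with $i<j$;
\item the closed neighborhoods of the links built so far;
\item the vertices harmful to some broom built so far.
\end{itemize}
Since $2L\eta\le\gamma_0$, it follows from~(1) that
\[
\mu(F)\le9m\gamma_{j-1}\le\phi\gamma_j/4 .
\]
So Lemma~\ref{l:short} applies to $F$ with $\gamma=\gamma_j$. Round $j$ has three steps. In the last two, the demands are treated one at a time, and $F$ is updated after each of them.

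\medskip\noindent\textbf{Step 1: the spider.}
Let $F'$ be the union of $F$ and the closed neighborhoods of all handles built so far. Then $\mu(F')\le3m\beta\le\phi^2/200$. Lemma~\ref{l:spider}, with $\gamma=\gamma_j$, gives a spider $T_j$ in $G\sm F'$. It is anticomplete to all earlier spiders, links and handles.

\medskip\noindent\textbf{Step 2: the brooms.}
Consider a demand between a leg $B$ of $T_j$ and a later spider. List the vertices reachable from $N[B]\sm F$ in $G\sm F$, by non-decreasing distance. Let $D$ be the shortest initial segment of the list such that $Y=N[D]\sm F$ has measure at least $\beta$. By Lemma~\ref{l:short}, $D$ exists and its vertices are at distance at most $\lceil1/(\phi\gamma_j)\rceil$. So suitable paths $P_y$ exist in $G\sm F$. Also $\mu(N[D])\le\beta+\eta+\mu(F)\le2\beta$. This is the broom of the demand.

\claim{2}{Given two different brooms, the tips $y$ of the first such that $P_y$ spoils a fraction greater than $\phi$ of the second form a fraction at most $\phi$ of the tips, in measure.}

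A path of the broom built later has at most $L$ vertices, none of them harmful to the broom built earlier. Choose one tip in each broom, independently and with probabilities proportional to $\mu$. The two paths touch with probability at most $\phi^2$. So~(2) follows from Markov's inequality.

\medskip\noindent\textbf{Step 3: the links.}
We maintain the following property.

\claim{3}{Each link spoils a fraction at most $2\phi$ of the broom of any other demand.}

A new broom cannot violate~(3), since its paths avoid $F$. Consider now a demand between a leg $B$ of $T_i$, $i<j$, and a leg $B'$ of $T_j$. Call a tip $y$ of its broom \emph{good} if:
\begin{enumerate}
\item[(i)] $P_y$ is anticomplete to all links built so far;
\item[(ii)] $P_y$ spoils a fraction at most $\phi$ of every other broom built so far;
\item[(iii)] $P_y$ is anticomplete to $T_k$ for all $k\le j$ with $k\ne i$.
\end{enumerate}
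By~(3), condition~(i) excludes a fraction at most $2m\phi$ of the tips. By~(2), condition~(ii) excludes a fraction at most $m\phi$. For $k<i$, condition~(iii) holds by the construction of the broom. For $k>i$, the spider $T_k$ is anticomplete to the handle, so (iii) fails only when $y\in N[T_k]$. Such tips have total measure at most $7m\gamma_m=7m\phi^2\beta$. Hence the good tips have measure at least $\beta/2\ge\gamma_j$.

By Lemma~\ref{l:short}, $G\sm F$ has a path $Q$ on at most $L$ vertices from $N[B']$ to a good tip $y$. Take $P_y\cup Q$ as the link. It touches $B$ and $B'$. By~(i), (iii) and the definition of $F$, it is anticomplete to all earlier links, and to all existing spiders other than $T_i$ and $T_j$. No vertex of $Q$ is harmful to an existing broom. So by~(ii), the link spoils a fraction at most $\phi+\phi^2$ of each other broom, and~(3) is preserved.

Later spiders are anticomplete to this link by Step~1. So after round $m$ we have a realization.
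\end{proof}

\section{The decomposition theorem}\label{s:main}

\subsection*{From spiders to subdivisions}

\begin{lemma}\label{l:plan}
For every subcubic graph $H$ there is a plan such that every graph in which it has a realization contains an induced subdivision of $H$.
\end{lemma}

\begin{proof}
Every subcubic graph is an induced subgraph of a cubic graph, so we may assume that $H$ is cubic. The plan has a spider $T_u$ for each vertex $u$ of $H$, a spider $T_e$ for each edge $e$, and a spider $T_{u,e}$ for each end $u$ of each edge $e$. For each pair $(u,e)$ there are four demands. Three join $T_{u,e}$ to the three legs of $T_u$, and the fourth joins $T_{u,e}$ to $T_e$. The legs named in $T_{u,e}$ and $T_e$ are arbitrary. After adding spiders with no demands, this is a plan of size $12|V(H)|$.

Consider a realization. Let $W_u$ be the union of $T_u$, the three spiders $T_{u,e}$ and the nine links between them. Let $W_e$ be the union of $T_e$ and its two links. All these sets are connected. Two of them touch only when they are $W_u$ and $W_e$ with $u$ an end of $e$. In that case $W_e$ touches $T_{u,e}$ and is anticomplete to the rest of $W_u$.

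For $e=uv$, let $P_e$ be the interior of a shortest path from $T_{u,e}$ to $T_{v,e}$ in the graph induced by $T_{u,e}\cup W_e\cup T_{v,e}$. It is a non-empty induced path in $W_e$, disjoint from $W_u$ and $W_v$. Its first vertex $z_{u,e}$ is the only one with a neighbor in $W_u$. Its last vertex $z_{v,e}$ is the only one with a neighbor in $W_v$. These two vertices lie in different links, so they are distinct.

Let $G_u$ be the connected graph induced by $W_u$ and the three vertices $z_{u,e}$. For a leg $B$ of $T_u$, let $Q_e$ consist of $z_{u,e}$, $T_{u,e}$ and the link from $T_{u,e}$ to $B$. The three sets $Q_e$ are connected, pairwise anticomplete, and touch $B$. By Lemma~\ref{l:repair}, $G_u$ has an induced tree containing the three vertices $z_{u,e}$. Choose a minimal one, so that all its leaves are among these vertices.

Take the union of these trees and of the paths $P_e$. In the graph it induces, exactly three edges leave the tree of $u$, one at each $z_{u,e}$. So exactly one vertex of each tree has degree~3, and all other vertices have degree~2. This graph is a subdivision of $H$.
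\end{proof}

\subsection*{Getting rid of sparse cuts}

\begin{proof}[Proof of Theorem~\ref{t:dec}]
Let $m$ be the size of the plan of Lemma~\ref{l:plan}, and put $\phi=\delta/(600m)$. Choose an integer $c\ge2$ such that $2\delta^c\le\phi^{6m+17}$ for all $\delta\le1/2$. We may assume that $\mu$ is $\delta^c$-light.

Start with $U=V(G)$ and $S=\emptyset$. Suppose that $\mu(U)>1/2$ and that some $X\subseteq U$ satisfies
\[
\mu(X)\le\mu(U)/2\qquad\text{and}\qquad\mu(N(X)\cap U)<\phi\,\mu(X).
\]
Then set $X$ aside, add $N(X)\cap U$ to $S$, and remove $N[X]$ from $U$. Repeat this as long as possible. At the end, $\mu(S)\le\phi$. The sets put aside have measure at most $1/2$, and they are anticomplete to each other and to $U$.

If $\mu(U)\le1/2$, then $S$ breaks $G$. Otherwise $G[U]$, with the measure $\mu/\mu(U)$, is a $\phi$-expander, and this measure is $2\delta^c$-light. By Lemmas~\ref{l:link} and~\ref{l:plan}, some set $S'$ with $\mu(S')\le\phi$ breaks $G[U]$. Add the sets put aside to its decomposition, as isolated nodes. So $S\cup S'$ breaks $G$, and its measure is at most $2\phi\le\delta$.

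For the algorithm, we need not test whether $G[U]$ is an expander. The proofs of Lemmas~\ref{l:short}, \ref{l:spider} and~\ref{l:link} are polynomial time constructions. They use~(E) only for sets that they compute: the balls $A_r$ in Lemma~\ref{l:short}, and the set $X$ obtained from a big component or block in Lemma~\ref{l:spider}. We run them on $G[U]$ and check~(E) at each use. If it fails, we set the offending set aside as above and start again. This happens at most $|V(G)|$ times. A run in which (E) never fails produces the set $S'$ and its decomposition, since it cannot produce a realization.
\end{proof}

\section{Stable sets}\label{s:stable}

We denote by $w$ the weight function, and by $\alpha(A)$ the maximum weight of a stable subset of $A$.

\subsection*{Stable sets in a strip decomposition}

The following reduction is from~\cite{CPPT}. We include its short proof.

\begin{lemma}[\cite{CPPT}]\label{l:match}
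Given a strip decomposition of $G$, one can list polynomially many sets, called \emph{pieces}, each contained in a block, with the following property. From a stable set $I_A\subseteq A$ of weight at least $\lambda\alpha(A)$ for every piece $A$, one can compute in polynomial time a stable set of $G$ of weight at least $\lambda\alpha(G)$.
\end{lemma}

\begin{proof}
The pieces are the sets $X_u$, the sets $X_t$ and, for each edge $e=uv$ of $R$, the sets
\begin{align*}
A_e^{\emptyset}&=X_e\sm(X_{e,u}\cup X_{e,v}), & A_e^{\{u\}}&=X_u\cup(X_e\sm X_{e,v}),\\
A_e^{\{u,v\}}&=A_e, & A_e^{\{v\}}&=X_v\cup(X_e\sm X_{e,u}).
\end{align*}
A \emph{selection} gives each edge $e$ a set $C(e)$ of its ends, so that these sets are pairwise disjoint. The pieces of the selection are:
\begin{itemize}
\item the sets $A_e^{C(e)}$;
\item the sets $X_u$ such that $u$ lies in no $C(e)$;
\item the sets $X_t$ such that no edge $e$ of $t$ has $|C(e)|=2$.
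\end{itemize}
A triangle has at most one edge with $|C(e)|=2$. So by~(a) and~(b), these pieces are pairwise anticomplete. For a stable set $I$, putting $C(e)=\{u: I\cap X_{e,u}\ne\emptyset\}$ gives a selection whose pieces cover $I$. It is therefore enough to find a selection that maximizes the sum of $w(I_A)$ over its pieces.

Compared with the empty selection, each choice $C(e)$ changes this sum by an amount that depends only on $e$ and $C(e)$. For each edge $e=uv$, add to $R$ a node $s_e$ adjacent to $u$ and $v$. Let the edges $uv$, $s_eu$ and $s_ev$ stand for $C(e)=\{u,v\}$, $\{u\}$ and $\{v\}$. Selections correspond to matchings of this graph, so a maximum weight matching gives the best one.
\end{proof}

\subsection*{Avoiding an unknown stable set}

We want the set $S$ of Theorem~\ref{t:dec} to carry little of the weight of an optimal stable set, which we do not know. We correct the measure by repeated doubling, in the manner of Clarkson~\cite{Cla}. Vertices with large neighborhoods are treated by the usual branching, as in~\cite{Bac,CPPT}.

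\begin{lemma}\label{l:list}
Let $H$ be subcubic, let $0<\delta\le1$, and put $\eta=(\delta/8)^c$, where $c$ is given by Theorem~\ref{t:dec}. The following task can be performed.
\begin{description}
\item[Input:] A weighted graph $G\in\Forb(H)$ on $n\ge2$ vertices.
\item[Output:] A list of pairs $(J,G')$. Here $J$ is a stable set, and $G'$ is an induced subgraph of $G\sm N[J]$, given with a strip decomposition whose blocks have at most $2n/3$ vertices. For every stable set $I$, some pair satisfies $w(J)+w(I\cap V(G'))\ge(1-\delta)w(I)$.
\item[Running time:] $n^{O(\log n/\eta)}$.
\end{description}
\end{lemma}

\begin{proof}
We first describe a procedure that knows $I$. It starts with $U=V(G)$, $J=\emptyset$, and $p(v)=1$ for every vertex $v$. If $U$ becomes empty, it outputs $J$ and the empty graph. Otherwise, it applies Theorem~\ref{t:dec} to $G[U]$, with $\delta/8$ in place of $\delta$ and with the measure
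\[
\mu(v)=\frac{3}{4|U|}+\frac{p(v)}{4p(U)} .
\]

\noindent\textbf{Case 1:} it gets a vertex $v$ with $\mu(N[v]\cap U)>\eta$. If $v\in I$, it adds $v$ to $J$ and removes $N[v]$ from $U$. If $v\notin I$, it removes $v$ from $U$. Then it repeats.

\smallskip\noindent\textbf{Case 2:} it gets a set $S$ and a decomposition. Then $p(S)\le\delta p(U)/2$, and each block has at most $2|U|/3$ vertices. If $w(I\cap S)\le\delta w(I)$, it outputs $(J,G[U\sm S])$ and stops. Otherwise, it doubles $p$ on $S$ and repeats.

\smallskip
Throughout, $J\subseteq I\subseteq J\cup U$ and $J$ is anticomplete to $U$. So the output is as required for $I$.

\claim{1}{There are at most $6\ln n/\delta$ doublings.}

Consider the first $d\ge1$ doublings. During this time $p(U)\le ne^{\delta d/2}$. Each doubling affects more than a fraction $\delta$ of the weight of $I$. So some vertex of $I$ is doubled more than $\delta d$ times, and it lies in $U$ each time. Hence $2^{\delta d}\le ne^{\delta d/2}$. Since $\ln2-1/2>1/6$, claim~(1) follows.

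\claim{2}{At the end, $|J|\le1+5\ln n/\eta$.}

The product $|U|\,p(U)$ starts at $n^2$, and it is at least~1 while $U\ne\emptyset$. By~(1), all doublings together multiply it by at most $n^3$. When a vertex enters $J$, one of its two factors is multiplied by at most $1-\eta$. So $(1-\eta)^{|J|-1}n^5\ge1$, and~(2) follows.

\smallskip
The run can be replayed from the final set $J$ and the number $d$ of doublings. In Case~1, test whether $v$ belongs to that set. In Case~2, stop at the $(d+1)$-th visit. We do this for all sets and all numbers within the bounds of~(1) and~(2). Every such run returns a pair of the required form, and one of them is the run for $I$.
\end{proof}

\subsection*{The algorithms}

\begin{proof}[Proof of Theorem~\ref{t:alg}]
We may assume $\varepsilon\le1$. Put $\ell=\lceil\log_{3/2}n\rceil$ and $\delta=\varepsilon/\ell$. Graphs with at most one vertex are solved directly. For a larger graph, compute the list of Lemma~\ref{l:list}. For each pair $(J,G')$, treat all pieces of $G'$ recursively, with the same $\delta$. Combine the results by Lemma~\ref{l:match} and add $J$. Return the best stable set found.

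By induction on $k$, the result has weight at least $(1-\delta)^k$ times the maximum on graphs with at most $(3/2)^k$ vertices. For $k=\ell$ this ratio is at least $1-\varepsilon$. The recursion has depth at most $\ell$. So the running time is $n^{O(\ell\log n/\eta)}$, where $1/\eta=(8\ell/\varepsilon)^c$. This gives the first algorithm.

For the exact algorithm, we may assume that $n$ is large. As long as some vertex $v$ has $|N[v]|>\sqrt n$ in the current graph, branch: either delete $v$, or take $v$ and delete $N[v]$. At most $\sqrt n$ vertices are taken on each branch, so there are $n^{O(\sqrt n)}$ resulting graphs. Those with at most $n/2$ vertices are solved recursively.

In each of the others, the uniform measure is $(2/\sqrt n)$-light. Theorem~\ref{t:dec} gives a set $S$ of size $O(n^{1-1/(2c)})$, and a decomposition of the rest with blocks of size at most $n/2$. For each stable subset of $S$, give weight~0 to its neighbors, solve the pieces recursively, and apply Lemma~\ref{l:match} with $\lambda=1$. Then discard those neighbors from the result and add the subset. The running time satisfies
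\[
\tau(n)\le2^{O(n^{1-1/(2c)})}\,\tau(n/2).
\]
So we may take $a=1/(2c)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:dich}]
By Theorem~\ref{t:alg}, the first condition implies the other two. If it fails, the class contains all subcubic graphs. On these, the stable set problem is APX-hard~\cite{AK}, so a QPTAS would solve every problem of NP in quasi-polynomial time. Under the Exponential Time Hypothesis this is impossible, and so is an algorithm running in time $2^{o(n)}$ on subcubic graphs~\cite{IPZ,JS}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:minor}]
Replace each vertex of $K$ of degree $d\ge1$ by a path on $d$ vertices, each of which receives one of the $d$ edges. The resulting graph $H$ is subcubic, and each of its subdivisions can be contracted to $K$. So every graph with no induced minor isomorphic to $K$ lies in $\Forb(H)$.
\end{proof}

\section{Conclusion}

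Our exponent $c$ grows with $H$. For classes that exclude an induced minor, the separators of~\cite{KL} have size about the square root of the number of edges. This suggests a better bound.

\begin{question}
Let $H$ be subcubic. Is every graph of $\Forb(H)$ with an $\eta$-light measure broken by a set of measure $O_H(\sqrt\eta)$?
\end{question}

Our approximation scheme is not polynomial. A positive answer to the next question would cover the intersection graphs of rectangles in the plane, so it is probably difficult.

\begin{question}
Is there a polynomial time approximation scheme for stable sets in $\Forb(H)$ when $H$ is subcubic?
\end{question}

When $H$ is not subcubic, Corollary~\ref{c:dich} rules out approximation schemes, but it leaves room for a constant factor.

\begin{question}
For every graph $H$, can maximum weight stable sets in $\Forb(H)$ be approximated within a constant factor in quasi-polynomial time?
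\end{question}

\end{document}
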